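# Universal Correction Term of Bose Gases at Every Integer Filling: the Lee–Huang–Yang Formula for Doped Mott Insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Bose–Hubbard model at zero temperature and at densities close to an arbitrary integer. For large $U/t$, we prove that the ground-state energy obeys the Lee–Huang–Yang formula as a function of the particle or hole doping. The mass and scattering length in the formula are those of the quasiparticles of the Mott insulator, and we compute both to first order in $t/U$. The proof also covers hard-core bosons on the cubic lattice and small short-range perturbations of that model, with no restriction on their sign.

## 1. Introduction

At low density $n$, the ground-state energy of a Bose gas depends on the interaction only through the scattering length $a_s$. Lee, Huang and Yang (LHY) [1] found

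$$\frac EN=\frac{2\pi\hbar^2na_s}{m}\Big[1+\frac{128}{15\sqrt\pi}\sqrt{na_s^3}+\cdots\Big],\tag{1}$$

and Wu [2] obtained the next term. In continuous space, the two terms shown are now rigorous for repulsive pair potentials, including hard spheres [3–5].

Less is known on lattices. Masaki-Kato, Motoyama and Kawashima [6] simulated hard-core bosons on the cubic lattice. Assuming an extended form of (1), they estimated $a_s=0.316(2)$ in lattice units. Rançon [7] pointed out that the two-body problem gives

$$a_{\rm hc}=\frac1{4\pi G(0)}=0.31487023\ldots,$$

where $G$ is the Green function of the lattice Laplacian. Mokrzański, Napiórkowski and Wojtkiewicz [8] proved the leading term of (1) for the Bose–Hubbard model. Their errors do not resolve the LHY term.

These works concern densities near zero. A dilute gas is also expected near every positive integer density, formed by the particles or holes added to a Mott insulator [9]. Rançon and Dupuis [10] predicted from renormalization-group arguments that it obeys (1) with an effective mass and scattering length, which they computed numerically. To our knowledge, this prediction has not been proved even at leading order. The background contains a finite density of virtual particle–hole pairs, and the quasiparticles have many-body interactions of both signs.

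Here we prove the prediction through LHY order, at every integer filling, for large $U/t$. We first reduce the problem to a hard-core model and then bound the energy of that model from both sides. The LHY coefficient assumed in Ref. 6 follows as a special case.

## 2. Lattice and Effective Models

We set the lattice constant to one. On the periodic cubic lattice of side $L$, the Bose–Hubbard Hamiltonian is

$$\mathcal H=-t\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)+\frac U2\sum_xn_x(n_x-1).\tag{2}$$

Its ground-state energy per site at density $n$ has a convex thermodynamic limit $e(n)$ [11].

Fix an integer $\nu\ge0$ and a sign $\sigma=\pm1$, with $\sigma=+1$ if $\nu=0$. Let $E_k$ be the lowest energy with $\nu L^3+\sigma k$ particles. Let $E_1'$ be the lowest energy for $k=1$ at momentum $(2\pi/L,0,0)$.

**Theorem 1.** *For each $\nu$ and all sufficiently small $t/U>0$, the limits*

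$$\Delta=\lim_{L\to\infty}(E_1-E_0),\quad D=\lim_{L\to\infty}\frac{L^2}{4\pi^2}(E_1'-E_1),\quad 8\pi Da_s=\lim_{L\to\infty}L^3(E_2-2E_1+E_0)\tag{3}$$

*exist. There is $\theta>0$ such that, as $\rho\downarrow0$,*

$$e(\nu+\sigma\rho)=e(\nu)+\Delta\rho+4\pi Da_s\rho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt{\rho a_s^3}+O(\rho^{1/2+\theta})\Big].\tag{4}$$

*With $P=\nu+(1+\sigma)/2$,*

$$\begin{aligned}D&=tP\Big[1+12(P-\sigma)\frac tU+O(t^2/U^2)\Big],\\ a_s&=a_{\rm hc}\Big[1-\frac{\pi a_{\rm hc}}3\,\frac{(3P+\sigma)(5P+\sigma)}{P}\,\frac tU+O(t^2/U^2)\Big].\end{aligned}\tag{5}$$

Here $D=\hbar^2/2m^*$. The ratio $t/U$ stays fixed as $\rho\to0$, so (4) includes all orders in $t/U$.

### 2.1 The hard-core model

Let $b_x$ be hard-core boson operators. Write $|O|^2=O^\dagger O$, and $\nabla_eb=b_x-b_y$ for a bond $e=\langle xy\rangle$. The Hamiltonian of Ref. 6 is $t(K-6N)$, where

$$K=\sum_e|\nabla_eb|^2 .$$

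Its hopping kernel $h_0$ has Fourier transform $\epsilon_0(p)=2\sum_i(1-\cos p_i)$. We consider $H^\pm=H\pm\delta\mathcal T$, where

$$H=\sum h(x-y)b_x^\dagger b_y+\frac12\sum V(xy;x'y')b_x^\dagger b_y^\dagger b_{x'}b_{y'},\qquad \mathcal T=\sum_{\{x,y,z\}}e^{-\operatorname{diam}}|b_xb_yb_z|^2.\tag{6}$$

Here diam is the diameter of the set of sites involved. The kernels are real, Hermitian and invariant under lattice symmetries. The kernel $V$ is symmetric within each pair and vanishes if $x=y$ or $x'=y'$. We assume

$$\epsilon(p):=\hat h(p)=p^2+O(p^4),\qquad |h(z)-h_0(z)|\le\delta e^{-|z|},\qquad |V|\le\delta e^{-\operatorname{diam}}.$$

Throughout, $\delta$ is small and fixed, $C$ and $c$ are positive constants, and $\int$ means $\int d^3p/(2\pi)^3$ over the Brillouin zone.

Since $b_x^2=0$, any path $\Gamma$ from $x$ to $y$ gives

$$|b_xb_y|^2\le|b_x-b_y|^2\le|\Gamma|\sum_{e\in\Gamma}|\nabla_eb|^2.\tag{7}$$

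The one-body part of $H-K$ is $-\frac12\sum(h-h_0)(x-y)|b_x-b_y|^2$. Hence $(1-C\delta)K\le H^\pm\le(1+C\delta)K$.

### 2.2 The scattering length

For even functions of the relative coordinate, put $(v\varphi)(r)=\sum_{x'y'}V(r0;x'y')\varphi(x'-y')$ and $\mathcal E(\varphi)=\langle\varphi,(2\epsilon+v)\varphi\rangle$. Define

$$g=8\pi a_s=\min\{\mathcal E(\varphi):\varphi(0)=0,\ 1-\varphi\in\ell^6\}.\tag{8}$$

On functions vanishing at the origin, $\mathcal E$ is comparable to $\|\nabla\varphi\|_2^2$. There is therefore a unique minimizer $f=1-u$. The function $w=2\epsilon u$ decays exponentially and satisfies

$$w(r)=(vf)(r)\quad(r\ne0),\qquad \hat w(0)=g.$$

For $\delta=0$, one has $u=G/G(0)$ and $g=g_0=8\pi a_{\rm hc}$. In general, $u(0)=1$ gives $w(r)=g_0\delta_{r,0}+O(\delta e^{-c|r|})$.

We use one Fourier estimate repeatedly. The derivatives of $\hat u=\hat w/2\epsilon$ of order $j$ are $O(|p|^{-2-j})$. Integration by parts shows that a smooth dyadic shell $|p|\sim k$ contributes at most

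$$Ck(1+k|x|)^{-5}\tag{9}$$

to $u(x)$. Summing the shells gives $|u|\le C/(1+|x|)$, and similarly $|\nabla u|\le C/(1+|x|)^2$.

The same argument gives $|u-G/G(0)|\le C\delta/(1+|x|)$. Since $c/(1+|x|)\le G(x)/G(0)<0.35$ for $x\ne0$, we have $0<u(x)<1/2$ there.

**Theorem 2.** *For small $\delta$, there is $\theta>0$ such that, as $\mu\downarrow0$,*

$$\lim_{L\to\infty}L^{-3}\inf\operatorname{spec}(H^\pm-\mu N)=-\frac{\mu^2}{2g}+c_0\mu^{5/2}+O(\mu^{5/2+\theta}),\qquad c_0=\frac{2\sqrt2}{15\pi^2}.\tag{10}$$

The upper bound is proved in Appendix B and the lower bound in Appendix C. The constant $c_0$ comes from the Bogoliubov integral

$$\frac12\int_{\mathbb R^3}\Big(\sqrt{p^4+2\mu p^2}-p^2-\mu+\frac{\mu^2}{2p^2}\Big)\frac{d^3p}{(2\pi)^3}=c_0\mu^{5/2}.\tag{11}$$

### 2.3 Relation between the two models

Set $U=1$ and introduce

$$q_x=\sigma(n_x-\nu),\qquad Q=\sum_xq_x,\qquad I=\tfrac12\sum_xq_x(q_x-1).$$

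Up to a constant and a multiple of $Q$, which we drop, $\mathcal H$ is $I$ plus hopping. Call a site *regular* if $q_x\in\{0,1\}$. In the $q$ basis, let $b_x=|0\rangle\langle1|$ and $N=\sum_x|b_x|^2$.

To work in finite dimension, impose $n_x\le(\nu+2)L^3$. This changes only sectors with more than $(\nu+2)L^3$ particles. In those sectors $I$ dominates the hopping and any chemical potential of order $t$, so they contain no grand-canonical ground state.

**Proposition 3.** *For small $t$, uniformly in $L$, a unitary commuting with $Q$ and the lattice symmetries transforms $\mathcal H$ into*

$$E_0+I+\lambda N+DH+\mathcal W,\qquad \pm\mathcal W\le CtI+D\delta\mathcal T.\tag{12}$$

*Here $H$ has the form (6) with $\delta=O(t)$, while $\lambda=O(t)$ and $D=tP+O(t^2)$. The coefficients of $\lambda N+DH$ agree with second-order degenerate perturbation theory up to $O(t^3)$, in an exponentially weighted norm.*

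The proof is in Appendix A. At this stage the coefficients may depend on $L$.

## 3. LHY Formula for the Lattice Model

We now prove Theorem 1.

**Equation of state.** Subtract $(\lambda+D\mu)Q$ from (12), with $\mu$ small. Since $|Q-N|\le2I$, the result is at least

$$E_0+D(H^--\mu N)+\tfrac12I.$$

This operator preserves the set of irregular sites. For a fixed such set, $H^--\mu N$ acts as the hard-core Hamiltonian compressed to states in which those sites are empty. Compression cannot lower the minimum, so we obtain a lower bound from the pure hard-core model. Trial states with all sites regular give an upper bound with $H^+$.

The uniform exponential bounds allow us to choose, from any sequence of sizes $L$, a subsequence along which the coefficients converge. Theorem 2 applies to the limiting coefficients, and its two bounds agree. Convexity and the Legendre transform give

$$e(\nu+\sigma\rho)-e(\nu)-\lambda\rho=D\Big[\frac g2\rho^2+c_0(g\rho)^{5/2}+O(\rho^{5/2+\theta})\Big].$$

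With $g=8\pi a_s$, this is (4). The expansion determines $\lambda$, $Da_s$ and $Da_s^{5/2}$. These constants are therefore independent of the subsequence.

**Identification of the constants.** By (12), $\mathcal W$ annihilates regular states with $Q=k\le2$. On these states the Hamiltonian is exactly $E_0+k\lambda+DH$. The rest of the same charge sector lies above $E_0+k\lambda+\frac12$. This identifies $E_0$ and proves the first two limits in (3).

The two-particle ground energy of $H$ is $O(L^{-3})$, whereas nonzero total momentum costs at least $cL^{-2}$. The ground state is thus a function $\varphi$ of the relative coordinate, which we normalize to mean one. The Poincaré and Sobolev inequalities give $\|\varphi\|_2^2=L^3+O(L^2)$ and $\|1-\varphi\|_6\le C$.

Lower semicontinuity now gives $\liminf\mathcal E(\varphi)\ge g$. Trial functions obtained by cutting off $u$ give the reverse inequality. This proves the third limit.

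**First-order coefficients.** Restore $U$. Virtual hops on bonds with labels $(0,0)$, $(0,1)$ and $(1,1)$ have squared amplitudes $t^2P(P-\sigma)$, $t^2(P^2-1)$ and $t^2P(P+\sigma)$. They cost $U$, $2U$ and $U$, respectively. Apart from a constant and a multiple of $N$, the second-order Hamiltonian is

$$-\frac{t^2}U\Big\{(3P^2+1)\sum_{\langle xy\rangle}|b_xb_y|^2+\sum_x\sum_{y\ne z}b_y^\dagger\big[P(P-\sigma)+2\sigma P|b_x|^2\big]b_z\Big\},$$

where $y$ and $z$ are neighbors of $x$. Its one-body part adds $(t^2/U)P(P-\sigma)(12\epsilon_0-\epsilon_0^2)$ to the dispersion. This gives $D$ in (5), as in the usual strong-coupling expansion [12].

To first order, the minimum (8) changes by the expectation of the perturbation in the unperturbed minimizer. That minimizer satisfies $\int2\epsilon_0\hat u^2=g_0$ and $\int2\epsilon_0^2\hat u^2=g_0^2/2$, and it equals $g_0/12$ on the six nearest neighbors. Hence

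$$Dg=tPg_0+\frac{t^2}U\Big[P(P-\sigma)\Big(12g_0-\frac{g_0^2}2\Big)-\frac{3P^2+1}{24}g_0^2-\frac{5\sigma P}6g_0^2\Big]+O(t^3/U^2).$$

Dividing by $D$ gives $a_s$ in (5). ∎

**Table I.** Parameters of the dilute gas to first order in $t/U$.

| Filling | Doping | $D/t$ | $a_s/a_{\rm hc}$ |
|---|---|---|---|
| 0 | particles | $1$ | $1-7.914\,t/U$ |
| 1 | holes | $1+24\,t/U$ | $1-2.638\,t/U$ |
| 1 | particles | $2+24\,t/U$ | $1-12.69\,t/U$ |
| 2 | holes | $2+72\,t/U$ | $1-7.419\,t/U$ |
| 2 | particles | $3+72\,t/U$ | $1-17.59\,t/U$ |

The first row agrees with the exact two-body relation $1/g=1/g_0+t/U$ [7].

## 4. Summary and Remarks

We have proved the LHY formula on both sides of every Mott lobe at small $t/U$, with parameters fixed by the one- and two-quasiparticle spectra. The scattering length estimated in Ref. 6 is the strong-coupling limit for all lobes. Equation (5) gives the first correction that distinguishes them.

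Taking $\delta=0$ in Theorem 2 proves (1) for the simulated hard-core model, with $a_s=a_{\rm hc}$. In the notation of Ref. 6, this establishes $c_1=1$.

We have not determined Wu's logarithm or the non-universal coefficient $c_3$. The exponent $\theta$ and the allowed range of $t/U$ have not been made explicit, and the argument does not reach the tip of a lobe. It neither assumes nor proves condensation in the thermodynamic limit.

## Appendix A. Reduction to the hard-core model

We use a flow that decouples only the sectors with at most two quasiparticles. Generators of this type were introduced by Fischer, Duffe and Uhrig [13], and rigorous block diagonalizations of related lattice models appear in Ref. 14. We need convergence uniformly in the volume and the occupation cutoff.

**Words.** The *letters* on a site are the matrix units $|q\rangle\langle q'|$ with $(q,q')\ne(0,0)$, together with

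$$\varpi=\mathbf 1(n\ge\nu+3),\qquad \alpha=a\varpi,\qquad \alpha^\dagger.$$

A *word* $W$ is a charge-conserving product of letters on distinct sites, containing at most two letters of type $\alpha$ or $\alpha^\dagger$. Let $|W|$ be the size of the smallest connected set containing its sites. For a translation-invariant formal sum $X=\sum x_WW$, put

$$\|X\|_\beta=L^{-3}\sum_W|x_W|e^{\beta|W|}.$$

Constants are recorded separately. For fixed $\beta$, the hopping term has norm $O(t)$.

The input of a word is *light* if all its letters are matrix units whose right labels are 0 or 1, with at most two 1's. Light output is defined using left labels. A side that is not light is *heavy*. Let $X_{\rm od}$ consist of the words with exactly one light side.

Suppose that $W$ has light input and heavy output. Its output has charge at most two, so it contains an irregular label. Thus $[I,W]=E(W)W$ with $E(W)\ge1$.

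Every irregular label satisfies $|q|\le q(q-1)$. Charge conservation then bounds the number of output 1's by $2+E(W)$. Consequently,

$$\sum_{x\in\operatorname{supp}W}(1+|q_x|+|q'_x|)\le CE(W).\tag{A1}$$

**The flow.** Define $S=\sum x_W(W-W^\dagger)/E(W)$, summing over these words. Then $[S,I]=-X_{\rm od}$.

A matrix unit multiplied by a letter gives zero, a multiple of a matrix unit, or $|0\rangle\langle0|$. The multiplier is one unless the letter is $\alpha$ or $\alpha^\dagger$, in which case it is at most $C(1+|q|+|q'|)^{1/2}$. We rewrite $|0\rangle\langle0|$ as

$$1-\varpi-\sum_{q\ne0,\ n\le\nu+2}|q\rangle\langle q|.$$

This has $\nu+4$ terms. Each common site of two words also saves a factor $e^{-\beta}$ in the weight, which compensates if $e^\beta\ge\nu+4$.

Only overlapping words contribute to a commutator, and at most two square-root multipliers occur. Summing over a common site and using (A1) gives

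$$\|[S,X]\|_\beta\le C_1\|X_{\rm od}\|_\beta\,\partial_\beta\|X\|_\beta.\tag{A2}$$

Starting from the hopping term and $\beta(0)=\log(\nu+4)+4$, solve

$$\dot X=-X_{\rm od}+[S,X],\qquad \dot\beta=-C_1\|X_{\rm od}\|_\beta .$$

The first equation is a unitary flow of $I+X$ that preserves the symmetries. By (A2),

$$\frac d{ds}\|X\|_{\beta(s)}\le-\|X_{\rm od}\|_{\beta(s)}.$$

Thus $\int_0^\infty\|X_{\rm od}\|_{\beta(s)}ds\le Ct$, and $\beta$ decreases by only $O(t)$. The finite-dimensional flow exists for all $s$ and converges, with $X_{\rm od}(\infty)=0$.

Using (A2) with a slightly smaller exponent, the time integral of $\|[S,X]\|$ is $O(t^2)$. Hence $X(\infty)=X(0)-X_{\rm od}(0)+O(t^2)$.

Duhamel's formula also gives $X_{\rm od}(s)=e^{-s}X_{\rm od}(0)+O(t^2)$, with the error integrated over $s$. Substituting once more, the second-order term on regular states with $Q\le2$ is $\frac12[S(0),X_{\rm od}(0)]$. This is the usual second-order perturbation operator, and the remainder is $O(t^3)$.

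**The limit.** Words with two light sides form $\lambda N+DH$. Their first-order part is nearest-neighbor hopping of amplitude $tP$. We choose $\lambda$ and $D$ so that $\epsilon(p)=p^2+O(p^4)$.

Each side of every remaining word contains an irregular site or three particles. By Cauchy–Schwarz, such a word is bounded by local terms of $I$ and three-particle projections. For $\alpha$ and $\alpha^\dagger$, we use $n\le Cq(q-1)$ when $n\ge\nu+2$.

First-order words occupy two sites, so three-particle projections first occur at order $t^2$. Summing the exponentially decaying coefficients proves (12). ∎

## Appendix B. Upper bound

We start from a Gaussian state, as in Ref. 15, and impose short-range correlations as in the Jastrow constructions of Ref. 5. We implement the correlations by a local quantum channel, which avoids a normalization denominator.

**Removing close pairs.** Let $R=\mu^{-\theta}$, with $\theta$ small. Put $\varphi=1-\chi_Ru$, where $\chi_R$ is a smooth radial cutoff equal to one up to $R$ and zero beyond $2R$. Then $\varphi(0)=0$, and $\frac12\le\varphi\le1$ elsewhere. Since $f$ minimizes (8),

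$$0\le\mathcal E(\varphi)-g\le C\|\nabla[(1-\chi_R)u]\|_2^2\le C/R.\tag{B1}$$

Given a state in bosonic Fock space, measure each pair of distinct sites with the Kraus operators $k_0=\varphi(x-y)^{n_xn_y}$ and $k_1=(1-k_0^2)^{1/2}$. Also measure whether each site is multiply occupied. All these measurements commute. Empty the multiply occupied sites and both sites of every pair with outcome 1. The result is a hard-core state.

The dual channel $\Phi$ does not increase norms, preserves number conservation, and enlarges supports by at most $2R$. It leaves the one-particle Hamiltonian unchanged. On two particles it replaces $H$ by $\varphi H\varphi$. Therefore

$$\Phi(H^+)=\sum h(x-y)a_x^\dagger a_y+\frac12\sum V'a^\dagger a^\dagger aa+\text{remainder},$$

and the relative-coordinate operator of $V'$ is $v'=\varphi(2\epsilon+v)\varphi-2\epsilon$.

To bound the remainder, apply $\Phi$ to each term $O$ of $H^+$ and subtract its one- and two-body parts. What remains vanishes unless the enlarged support contains $j\ge3$ particles. It is bounded by $C\|O\|j(j-1)(j-2)$. The total remainder per site is thus at most $CR^C$ times the supremum of the three-particle density.

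Set $f'=f/\varphi$ off the origin and $f'(0)=1$. Put $u'=1-f'$ and $w'=2\epsilon u'$. The scattering equation gives $v'f'=w'$. Since $u'-u$ has finite support and $\ell^1$ norm $O(R^2)$,

$$\hat w'(p)=g+O(R^2p^2),\qquad \langle1,v'1\rangle=\mathcal E(\varphi).$$

**The Gaussian state.** Take condensate density $\rho_0=\mu/g$ and define

$$\mathsf A=\epsilon+\mu,\qquad \mathsf B=\rho_0\hat w',\qquad \omega=\sqrt{\mathsf A^2-\mathsf B^2}.$$

Choose normal and anomalous covariances $\hat\gamma=\frac12(\mathsf A/\omega-1)$ and $\hat\xi=-\mathsf B/2\omega$. The zero mode is omitted before taking $L\to\infty$.

We have $\omega^2=\epsilon(\epsilon+2\mu)(1+O(\mu R^2))$, and hence

$$\hat\gamma\le\frac{C\mathsf B^2}{|p|(p^2+\mu)^{3/2}},\qquad |\hat\xi+\rho_0\hat u'|\le\frac{C\mu|\mathsf B|}{p^2(p^2+\mu)}.$$

Integration yields

$$\rho_+:=\gamma(0)\le C\mu^{3/2},\qquad |\gamma(x)-\rho_+|\le CR^C\mu^2|x|^2,\qquad |\xi+\rho_0u'|\le CR^C\mu^{3/2}.$$

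By Wick's theorem, the two- and three-particle densities are $O(R^C\mu^2)$ and $O(R^C\mu^3)$. The channel therefore removes a density $O(R^C\mu^2)$. The interaction energy per site is

$$\tfrac12\rho_0^2\langle f',w'\rangle+\rho_0\langle w',\xi+\rho_0u'\rangle+2\rho_0\rho_+\mathcal E(\varphi)+O(R^C\mu^3).$$

Use $\langle f',w'\rangle=g-\int\hat w'^2/2\epsilon$ and $\mathsf A\hat\gamma+\mathsf B\hat\xi=(\omega-\mathsf A)/2$. The expectation of $H^+-\mu N$ per site becomes

$$-\frac{\mu^2}{2g}+\frac12\int\Big(\omega-\mathsf A+\frac{\mathsf B^2}{2\epsilon}\Big)+2\rho_0\rho_+\big(\mathcal E(\varphi)-g\big)+O(R^C\mu^3).$$

The integral term differs from (11) by $O(R^C\mu^3)$. By (B1), the total error is $O(\mu^{5/2}/R+R^C\mu^3)$, which proves the upper bound. ∎

## Appendix C. Lower bound

The dressed annihilation operators below follow the approach of Brooks and collaborators [16]. The separation of momenta goes back to Ref. 4, the mirror construction is used in Ref. 17, and overlapping partitions appear in Ref. 18. The moment estimate follows the commutator method of Ref. 19. We prove each estimate in the form needed here.

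### C.1 Boxes

A box of scale $\ell$ is a rectangle $B$ with sides in $[\ell,2\ell]$. Let $d_x\ge1$ be the distance from $x$ to its complement, and define $d_e$ likewise for bonds.

Let $\phi_p$ be the real Neumann cosine basis, so that $|\phi_p|\le C\ell^{-3/2}$. For a multiplier $\hat m$, write

$$m^B(x,y)=\sum_p\hat m(p)\phi_p(x)\phi_p(y)=\sum_{y'}m(x-y'),$$

where $y'$ runs over $y$ and its mirror images.

Embed hard-core states in bosonic Fock space, where $a_x\Psi=b_x\Psi$. Let $n$ be the particle number in $B$, let $a_0$ annihilate the constant mode, and put $n_+=n-a_0^\dagger a_0$. On hard-core states define

$$H_B=\sum_p\epsilon(p)a_p^\dagger a_p+V_B-\delta\mathcal T_B-s\,\partial_B,\qquad \partial_B=\sum_{e\subset B}e^{-d_e/4}|\nabla_eb|^2,$$

with $s=O(\delta)$. The subscript $B$ restricts an interaction to sites in $B$.

For any partition into boxes, $H^-\ge\sum_BH_B$ for a suitable $s$. Indeed, (7) bounds the omitted terms and the added mirror terms by $C\delta$ times the boundary sums and the bonds crossing walls. The crossing bonds of $K$ absorb the latter. The same argument subdivides $H_B$ once more, with $s$ increased by $C\delta$.

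We also have $\frac12K_B\le H_B\le2K_B$, and

$$K_B\ge c\ell^{-2}n_+,\qquad K_B\ge cn^2/|B|\quad(n\ge C).\tag{C1}$$

The first inequality is the Neumann gap. For the second, split $B$ into at most $n/2$ boxes $B'$ with comparable sides and volumes $O(|B|/n)$. At least half the particles share a box with another particle.

For such a particle, with all others fixed, the wave function vanishes somewhere in $B'$. The discrete Sobolev inequality gives $\|\varphi\|_\infty\le C\|\nabla\varphi\|_2$. Its kinetic energy is therefore at least $c/|B'|$, which proves (C1).

It follows that $H_B-\mu n\ge c\ell^{-2}n_+$ for $n>C_0\mu|B|$, with a suitable $C_0$. We henceforth take $n\le C_0\mu|B|$.

### C.2 Elimination of high momenta

Let $\Psi$ be a normalized hard-core state with $n$ particles. We treat two cases together.

- **Small boxes.** Take $\ell=\varepsilon\mu^{-1/2}$ and $\kappa=1/\ell$, with $\varepsilon$ small and fixed.
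- **Large boxes.** Take $\ell=M\mu^{-1/2}$ and $\kappa=M\mu^{1/2}$, with $M=\mu^{-\theta}$ and $\theta$ small.

Write $\lesssim$ for an inequality up to a factor $CM^C$, omitting $M$ in small boxes. In large boxes we assume

$$\langle n_+\rangle\lesssim1,\qquad \langle n_+^2\rangle\lesssim\ell^{2/3}.\tag{C2}$$

This is proved in C.3 for the relevant states. Terms $\lesssim\ell^{-13/6}$ are then smaller than $\mu$ and are called *negligible*.

Let $\mathcal L=\{p:|p|\le\kappa\}$. The other modes are *high*, and $n_H$ counts their particles. Put

$$\psi_x=\sum_{p\in\mathcal L}\phi_p(x)a_p,\qquad \Pi_x=\psi_x^2=\Pi^0+\Pi'_x,\qquad \Pi^0=a_0^2/|B|,\qquad \bar\Pi_{xy}=\tfrac12(\Pi_x+\Pi_y).$$

Define the operator-valued kernels

$$A_{xy}=a_xa_y,\qquad J_{xy}=w^B(x,y)\bar\Pi_{xy},\qquad Z_{xy}=f(x-y)\bar\Pi_{xy},\qquad Y=A-Z.$$

Their inner product is $\langle A,J\rangle=\sum_{xy}\langle A_{xy}\Psi,J_{xy}\Psi\rangle$. Indices $p,q$ denote cosine components.

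For $p,q$ both high, set $\eta_{pq}=J_{pq}/(\epsilon(p)+\epsilon(q))$, and otherwise set $\eta_{pq}=0$. For high $p$, define

$$\zeta_p=\sum_qa_q^\dagger\eta_{pq},\qquad c_p=a_p+\zeta_p,\qquad \mathcal D=\sum_{p\notin\mathcal L}\epsilon(p)\|c_p\Psi\|^2.$$

**Lemma 4.** *Put $\mathsf r=\mu^2\kappa^{-2}\langle n_H\rangle+\mu^2\ell^2\log\ell$. In both cases,*

$$\langle H_B\rangle\ge\sum_{p\in\mathcal L}\epsilon(p)\langle a_p^\dagger a_p\rangle+\frac g2\sum_x\|\Pi_x\Psi\|^2+\|\Pi^0\Psi\|^2\sum_{p\in\mathcal L\setminus0}\frac{g^2}{4\epsilon(p)}+\frac{\mathcal D}2-C\mathsf r,\tag{C3}$$

$$\langle n_H\rangle\le C\kappa^{-2}\mathcal D+C\mu^2\ell^3/\kappa.\tag{C4}$$

*For small $\mu$, the constants do not depend on $\varepsilon$.*

*Proof.* We have $\|\Pi^0\|\le C\mu$. In small boxes, $\mathcal L=\{0\}$ and $\Pi'=0$.

In large boxes, $\Pi'_x$ is a combination of $\lesssim1$ operators $a_ka_l$ with $(k,l)\ne(0,0)$ and coefficients $O(\ell^{-3})$. The same holds for $\Pi'_{pq}=\sum_x\phi_p(x)\phi_q(x)\Pi'_x$, which vanishes for $|p-q|>2\kappa$. Since $n\lesssim\ell$,

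$$|\Pi'_x|^2,\ |\Pi'_{pq}|^2\lesssim\ell^{-5}n_+,\qquad \|(\Pi_x-\Pi_y)\Psi\|\lesssim|x-y|\ell^{-7/2}.\tag{C5}$$

Superscript $0$ and a prime will denote the parts arising from $\Pi^0$ and $\Pi'$.

*Step 1: the pair kernel.* Let $u^H(x,y)=\sum_{p\notin\mathcal L}\hat u(p)\phi_p(x)\phi_p(y)$. Smoothing the cutoff changes this kernel by $O(\kappa)$. By (9), the direct image then differs from $u(x-y)$ by $O(\kappa)$. The other images contribute $O(1/d_x)$. Thus

$$|u^H(x,y)-u(x-y)|\le C(\kappa+1/d_x).\tag{C6}$$

The cosine components of $\eta-u^H\bar\Pi$ are $m(p,q)\Pi'_{pq}$, with $|m|\le C\kappa(|p|+\kappa)^{-3}$ for $|p-q|\le2\kappa$. Summing them gives

$$Z+\eta=\bar\Pi+(u^H-u)\Pi^0+\Theta,\qquad \|\Theta_{xy}\Psi\|\lesssim\ell^{-5/2}\Big(\frac{\log\ell}\ell+\frac1{d_x}\Big).\tag{C7}$$

In small boxes, $\Theta=0$.

*Step 2: kinetic energy.* Expanding $\mathcal D$ and normal ordering gives the identity

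$$\sum_{p\notin\mathcal L}\epsilon(p)\langle a_p^\dagger a_p\rangle=\mathcal D-\operatorname{Re}\langle A,J\rangle_{HH}-\tfrac12\langle\eta,J\rangle-\mathcal R,\tag{C8}$$

where $HH$ restricts both indices to high modes, and

$$\mathcal R=\sum_{pqq'}\epsilon(p)\langle a_{q'}\eta_{pq}\Psi,a_q\eta_{pq'}\Psi\rangle.$$

Since $\eta^0_{pq}=\delta_{pq}\hat u(p)\Pi^0$ for high $p$, its contribution is at most $C\mu^2\kappa^{-2}\langle n_H\rangle$.

By (C5), the mixed terms are $\lesssim\ell^{-5/2}\langle n_+\rangle^{1/2}\langle n_+^2\rangle^{1/2}$. The doubly primed terms are $\lesssim\ell^{-3}\langle n_+^2\rangle$. Both are negligible.

Similarly,

$$\sum_p\|\zeta_p^0\Psi\|^2\le C\mu^2\big(\ell^3/\kappa+\kappa^{-4}\langle n_H\rangle\big),\qquad \sum_p\|\zeta'_p\Psi\|^2\lesssim\ell^{-1/3}.$$

Since $\mu\kappa^{-2}$ is small, $a_p=c_p-\zeta_p$ now gives (C4).

*Step 3: interaction.* Both $Y_{xx}\Psi$ and $Z_{xx}$ vanish. Off the diagonal, $vf=w$ shows that $VZ-J$ consists only of boundary terms and differences $\Pi_x-\Pi_{x'}$. Their coefficients are $O(\delta)$ and decay exponentially.

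Insert $A=Y+Z$ into $\langle V_B\rangle=\frac12\langle A,VA\rangle$. By (C5) and Cauchy–Schwarz,

$$\langle V_B\rangle\ge\operatorname{Re}\langle A,J\rangle-\tfrac12\operatorname{Re}\langle Z,J\rangle-C\delta\|Y\|_*^2-C\mathsf r,\tag{C9}$$

where $\|Y\|_*^2=\sum_{xy}e^{-c|x-y|}\|Y_{xy}\Psi\|^2$.

*Step 4: terms of either sign.* We claim that

$$\|Y\|_*^2+\langle\mathcal T_B\rangle+\langle\partial_B\rangle\le C(\mathcal D+\mathsf r).\tag{C10}$$

In position space, $a_x=\psi_x+c_x-\zeta_x$ and $a_y\zeta_x=\eta_{xy}+\zeta_xa_y$. Subtracting $Y_{yy}\Psi=0$ gives, on $\Psi$,

$$Y_{xy}=a_y(c_x-c_y)+a_y(\psi_x-\psi_y)-(\zeta_x-\zeta_y)a_y-\big[(Z+\eta)_{xy}-(Z+\eta)_{yy}\big].$$

Write the first three differences as sums of bond gradients. The four terms contribute to $\|Y\|_*^2$ as follows.

1. Every occupation number in $c_x\Psi$ is at most two. The first term therefore contributes at most $C\sum_e\|\nabla_ec\,\Psi\|^2\le C\mathcal D$.
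2. The second vanishes in small boxes. In large boxes it contributes $\lesssim\kappa^2\ell^{-3}n\langle n_+\rangle$, which is negligible.
3. The operator $\nabla_e\zeta$ is a sum of $\lesssim1$ terms $a^\dagger(F)a_ka_l$, with $F$ high and $\|F\|_2\le C\ell^{-3}$. The norm bound follows from $|F(q)|\le C\ell^{-9/2}/|q|$. Since $a(F)a^\dagger(F)\le\|F\|_2^2(n_++1)$, the third term contributes $\lesssim\mu^2n\langle n_++1\rangle$.
4. By (C5)–(C7), the fourth contributes at most $C\mu^2\sum_x(\kappa+1/d_x)^2\le C\mu^2\ell^2$.

The last three contributions are $O(\mathsf r)$.

For triples, use $a_za_xa_y=a_zY_{xy}+a_zZ_{xy}$. The vector $Y_{xy}\Psi$ is hard-core, so the first part contributes at most $C\|Y\|_*^2$. The second contributes $\lesssim\mu^2n$.

For $\partial_B$, split $\nabla_ea=\nabla_ec+\nabla_e\psi-\nabla_e\zeta$. The first part costs $C\mathcal D$. The parts containing $\psi$ and $\zeta'$ are $\lesssim\ell^{-3}\langle n_+\rangle$ and $\lesssim\ell^{-3}\langle n_+^2\rangle$, respectively.

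Finally, $\nabla_e\zeta^0=a^\dagger(F_e)\Pi^0$ with $\|F_e\|_2\le C$. Normal ordering its square gives $C\mu^2\ell^2$ from the boundary sum, plus at most

$$\sum_e\|a(F_e)\Pi^0\Psi\|^2\le C\mu^2\kappa^{-2}\langle n_H\rangle.$$

This proves (C10).

*Step 5: main terms.* Adding (C8) and (C9) leaves

$$\operatorname{Re}\langle A,J\rangle_{\text{not }HH}-\tfrac12\operatorname{Re}\langle Z+\eta,J\rangle.$$

Only momenta up to $3\kappa$ occur in the first term, so replacing $\hat w$ by $g$ has negligible cost. The part with two low indices is then $g\sum_x\|\Pi_x\Psi\|^2$.

By orthogonality, every term with one high index contains at least three operators of nonzero momentum. These terms are

$$\lesssim\ell^{-3}(n\langle n_+\rangle)^{1/2}\langle n_+^2\rangle^{1/2}\lesssim\ell^{-13/6}.\tag{C11}$$

For the second term, use (C7) and $\sum_yw^B(x,y)=g$. Applying (C6) with $\kappa=1/\ell$ and then subtracting the nonzero low modes gives

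$$\sum_{xy}w^B(x,y)\big[u^H(x,y)-u(x-y)\big]=-\sum_{p\in\mathcal L\setminus0}\frac{g^2}{2\epsilon(p)}+O(\ell^2\log\ell).$$

The primed errors are $\lesssim\ell^{-5/2}\log\ell$. Therefore

$$\operatorname{Re}\langle Z+\eta,J\rangle=g\sum_x\|\Pi_x\Psi\|^2-\|\Pi^0\Psi\|^2\sum_{p\in\mathcal L\setminus0}\frac{g^2}{2\epsilon(p)}+O(\mathsf r).$$

For small $\delta$, (C10) absorbs all remaining terms into $\mathcal D/2+C\mathsf r$. This proves (C3). ∎

### C.3 Proof of the moment bounds

In a small box, $a_0^{\dagger2}a_0^2\ge n^2-n-2nn_+$. Combine (C3) and (C4), choose $\varepsilon$ small, and minimize over $n$. Together with (C1), this gives, for all particle numbers,

$$H_B-\mu n\ge-\frac{\mu^2}{2g}|B|+c\ell^{-2}n_+-C\mu\log(1/\mu).\tag{C12}$$

Now partition a large box twice into small boxes, keeping the interior walls of the two partitions at least a quarter of the small scale apart. Adjacent boxes of the first partition overlap a common box of the second in a fixed fraction of their volumes.

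Comparing the means of a one-particle function along chains of such boxes gives $n_+^B\lesssim\sum_{B'}n_+^{B'}$, where the sum includes both partitions. Averaging (C12) over the partitions yields

$$H_B-\mu n\ge-\frac{\mu^2}{2g}|B|+M^{-C}\mu\,n_+-M^C\mu.\tag{C13}$$

Let $\Psi$ be an $n$-particle ground state of $H_B$, with energy $E$. We may assume $E-\mu n\le(-\mu^2/2g+c_0\mu^{5/2})|B|$, since otherwise the desired lower bound already holds. In particular, $E\lesssim\ell^{-1}$.

Put $\bar b=|B|^{-1/2}\sum_xb_x$ and $\mathcal N=n-\bar b^\dagger\bar b$. This is the compression of $n_+$ to hard-core states. Applying (C13) to $\Psi$ and $\mathcal N\Psi$ gives

$$\langle\mathcal N\rangle\lesssim1,\qquad \langle\mathcal N^3\rangle\lesssim\langle\mathcal N^2\rangle+\ell^2\Xi,\qquad \Xi=\langle\mathcal N\Psi,(H_B-E)\mathcal N\Psi\rangle.$$

Every term of $H_B$ is a multiple of $O^\dagger O'$, with $O$ and $O'$ of the form $b_x-b_y$, $b_xb_y$ or $b_xb_yb_z$. These commute with $\bar b$, and

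$$|[O,\bar b^\dagger]|^2\le C|B|^{-1}\sum_{x\in\operatorname{supp}O}|b_x|^2.$$

Cauchy–Schwarz and (7) imply, for every hard-core $n$-particle vector $\chi$,

$$|\langle\chi,[H_B,\mathcal N]\Psi\rangle|\le Cn|B|^{-1/2}\big(\|\chi\|\,\|K_B^{1/2}\Psi\|+\|K_B^{1/2}\chi\|\big).$$

Take $\chi=\mathcal N\Psi$. The left side is $\Xi$, and $\|K_B^{1/2}\chi\|^2\le2(\Xi+E\|\chi\|^2)$. Hence $\Xi\lesssim\ell^{-1}(\|\chi\|+1)$.

With $y=\langle\mathcal N^2\rangle$, we obtain

$$y^2\le\langle\mathcal N\rangle\langle\mathcal N^3\rangle\lesssim y+\ell(\sqrt y+1),$$

so $y\lesssim\ell^{2/3}$. The part of $n_+\Psi$ outside the hard-core space has squared norm at most $2n^2/|B|$. This proves (C2).

### C.4 The remaining Bogoliubov problem

Apply (C3) to this ground state, and put $\mu_n=gn/|B|$. Expand $\sum_x|\Pi_x|^2$ in low modes. Terms with three or four nonzero momenta are negligible, as in (C11).

Let $\beta_p=a_0^\dagger a_p/\sqrt n$. On the $n$-particle space, $\beta_p^\dagger\beta_p\le a_p^\dagger a_p$ and $[\beta_p,\beta_p^\dagger]\le1$. Using $a_0^\dagger a_0=n-n_+$, we find

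$$\begin{aligned}E\ge{}&\frac{gn^2}{2|B|}+\sum_{p\in\mathcal L\setminus0}\Big\langle(\epsilon(p)+\mu_n)\beta_p^\dagger\beta_p+\frac{\mu_n}2(\beta_p^2+\beta_p^{\dagger2})+\frac{\mu_n^2}{4\epsilon(p)}\Big\rangle\\&+\frac{\mathcal D}2-C\mu\langle n_H\rangle-C\mu M^2\log\ell.\end{aligned}$$

By (C4), $C\mu\langle n_H\rangle\le\mathcal D/2+C\mu M^2$. Completing the square bounds each summand below by

$$\frac12\Big(\sqrt{\epsilon^2+2\mu_n\epsilon}-\epsilon-\mu_n+\frac{\mu_n^2}{2\epsilon}\Big).$$

This expression is nonnegative, decreasing in $\epsilon$, and at most $C\min(\mu^2/p^2,\mu^3/p^4)$. Replacing $\epsilon$ by $p^2$ has negligible cost.

Each summand then dominates the average over the momentum cell on its outward side. The missing cell at zero and the region $|p|>\kappa$ each contribute $O(\mu M^2)$. By (11),

$$\frac{E-\mu n}{|B|}\ge\frac{(\mu_n-\mu)^2-\mu^2}{2g}+c_0\mu_n^{5/2}-C\mu^{5/2}\frac{\log(1/\mu)}M.$$

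Since $\mu_n\le C\mu$, minimizing over $\mu_n$ changes the value at $\mu_n=\mu$ by $O(\mu^3)$. Summing over boxes and decreasing $\theta$ proves the lower bound in (10). ∎
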